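\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\BB}{\mathcal B(\ell_2)}
\newcommand{\QQ}{\mathcal Q(\ell_2)}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Lifting homomorphisms in the Cohen model]{Lifting homomorphisms into the Calkin algebra and other coronas in the Cohen model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
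Let $\QQ=\BB/\K$ be the Calkin algebra, where $\K$ is the ideal of compact operators. We prove that in the Cohen model every $*$-homomorphism into $\QQ$ from the multiplier algebra of a stable C*-algebra, or from a properly infinite von Neumann algebra, lifts to a representation after conjugation by a partial isometry. An analogous lifting exists for the target $\Q(\CC\otimes\K)$ whenever $\CC$ is separable and exact. Hence, in this model, the corona $\Q(\A\otimes\K)$ embeds into $\QQ$ exactly when $\A$ embeds into $\K$, all endomorphisms of $\QQ$ are trivial, and all its automorphisms are inner. We also show that in this model $\A\otimes(\ell_\infty/c_0)$ embeds into $\QQ$, for a separable unital $\A$, exactly when $\A$ is MF. In contrast, $\wp(\N)/Fin$ has nontrivial automorphisms in the Cohen model.
\end{abstract}

\maketitle

\section{Introduction}

Write $\K$ for the ideal of compact operators in $\BB$ and $\QQ=\BB/\K$ for the Calkin algebra. More generally, $\Q(\D)=\M(\D)/\D$ is the corona of a C*-algebra $\D$, and $\pi$ is the quotient map. As in \cite{vaccaro}, $\E$ stands for the class of C*-algebras admitting an injective $*$-homomorphism into $\QQ$.

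Under {\sf CH} this class contains every C*-algebra of density at most $2^\omega$ \cite{fhv}, and $\QQ$ has outer automorphisms \cite{pw}. Under the Open Coloring Axiom {\sf OCA} all automorphisms of $\QQ$ are inner \cite{farah-inner}, and all its unital endomorphisms are unitarily equivalent to finite amplifications $a\mapsto a\otimes 1_d$ \cite{vaccaro}. Forcing axioms also exclude many reduced products from $\E$ \cite{mv-forcing}.

Much less has been known in the Cohen model, obtained by adding $\omega_2$ Cohen reals to a model of {\sf CH}. There $\wp(\N)/Fin$ has nontrivial automorphisms \cite{ss}. G\l odkowski and Koszmider \cite{gk} proved that nevertheless $(c_0(2^\omega))^\N\notin\E$. They deduced that $\Q(\A\otimes\K)\notin\E$ if $\A$ has $2^\omega$ pairwise orthogonal projections. They also proposed developing the theory of $\QQ$ in this model and recorded as open whether it has outer automorphisms there.

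We show that in the Cohen model the homomorphisms from coronas of stabilizations into $\QQ$ can be described completely. Call a $*$-homomorphism $\Phi\colon M\to\Q(\D)$ on a unital C*-algebra $M$ \textbf{liftable} if there are a $*$-homomorphism $\rho\colon M\to\M(\D)$ and $v\in\Q(\D)$ with
$$v^*v=\Phi(1)\quad\text{and}\quad\pi(\rho(x))=v\Phi(x)v^*\ \text{ for all }x\in M.$$

\begin{theorem}\label{main}
In the Cohen model, let $\A$ be any C*-algebra and $\CC$ a separable exact C*-algebra. Every $*$-homomorphism from $\M(\A\otimes\K)$, or from a properly infinite von Neumann algebra, into $\Q(\CC\otimes\K)$ is liftable. Moreover:
\begin{itemize}
\item $\Q(\A\otimes\K)$ embeds into (is isomorphic to) $\Q(\CC\otimes\K)$ if and only if $\A\otimes\K$ embeds into (is isomorphic to) $\CC\otimes\K$;
\item $\Q(\A\otimes\K)\in\E$ if and only if $\A$ embeds into $\K$;
\item a properly infinite von Neumann algebra is in $\E$ if and only if it embeds into $\BB$;
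\item every unital endomorphism of $\QQ$ is unitarily equivalent to a finite amplification, and every automorphism of $\QQ$ is inner;
\item for separable unital $\A$, we have $\A\otimes(\ell_\infty/c_0)\in\E$ if and only if $\A$ is MF.
\end{itemize}
\end{theorem}

\begin{proof}
Combine Theorem \ref{general}, Corollaries \ref{coronas} and \ref{calkin}, and Theorem \ref{mf}.
\end{proof}

The obstruction in \cite{gk} requires $\A$ to be nonseparable. Theorem \ref{main} also excludes from $\E$ the coronas of the stabilizations of $C[0,1]$, of the CAR algebra and of $\mathcal O_2$. It is optimal, since the coronas of stabilizations which it leaves in $\E$ belong to $\E$ in {\sf ZFC}. Likewise, the last item excludes reduced powers of separable algebras, such as $\ell_\infty(\mathcal O_2)/c_0(\mathcal O_2)$.

The closest earlier lifting results are those of Farah \cite{farah-inner} and Vaccaro \cite{vaccaro} for maps from $\QQ$ to itself, and of McKenney and Vignati \cite{mv-forcing,vignati} for isomorphisms of coronas. All of them assume {\sf OCA}, which fails in the Cohen model. In {\sf ZFC}, particular coronas were distinguished from $\QQ$ in \cite{farah-kazhdan}.

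Our argument draws on three sources. The first is the Kazhdan projection which Farah used in \cite[\S5]{farah-index} to show that endomorphisms of $\QQ$ cannot reverse the Fredholm index. We extend his construction to exact coefficients and extract from it an asymptotic lifting defined on all of $\BB^\N$. The second is the triviality of almost coinciding families in the Cohen model \cite{kamo} (see also \cite{dsv}), of which we prove a metric variant. The third is the method of symmetric conditions of \cite{gk}, whose result generalizes one of Dow \cite{dow}. We need a version of it with three copies. The use of Ulam stability for lifting problems in $\QQ$ goes back to \cite{farah-inner}.

Section 2 collects the tools, including the only two forcing arguments. Section 3 proves the lifting theorem for the domain $\BB$. Section 4 completes the proof of Theorem \ref{main}, and Section 5 contains a {\sf ZFC} complement and questions.

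\section{Preliminaries}

\subsection{Notation}
We write $\prod\A_k$ for the algebra of bounded sequences and $\bigoplus\A_k$ for its ideal of sequences tending to zero in norm. Elements of $\A$ are identified with constant sequences in $\A^\N=\prod\A$. A separable C*-algebra is \textbf{MF} if it embeds into some $\prod M_{d_k}/\bigoplus M_{d_k}$ \cite{bk}. We regard $\M(\D)$ as a subalgebra of $\D^{**}$.

In $\BB$, the matrix units are $e_{ij}$, the unilateral shift is $s$, and $Q_j=1-s^j(s^j)^*$ is the projection onto the first $j$ basis vectors.

\subsection{Approximate homomorphisms and liftings}
A map $\psi$ between C*-algebras is a \textbf{$\delta$-$*$-homomorphism} if, for all contractions $a,b$ and scalars $|t|\le1$, we have $\|\psi(a)\|\le1+\delta$ and each of
$$\psi(a+b)-\psi(a)-\psi(b),\quad\psi(ta)-t\psi(a),\quad\psi(ab)-\psi(a)\psi(b),\quad\psi(a^*)-\psi(a)^*$$
has norm at most $\delta$.

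\begin{theorem}[McKenney and Vignati \cite{mv-ulam}]\label{ulam}
For every $\e>0$ there is $\delta>0$ such that every $\delta$-$*$-homomorphism from a unital AF algebra into a von Neumann algebra is within $\e$ of a $*$-homomorphism, uniformly on the unit ball.
\end{theorem}

In the rest of this subsection $\D$ is separable and $\Phi\colon\BB\to\Q(\D)$ is a $*$-homomorphism.

\begin{definition}
For $\e\ge0$, an \textbf{$\e$-lifting} of $\Phi$ is a pair $(\rho,v)$ such that
\begin{itemize}
\item $\rho\colon\BB\to\D^{**}$ is a normal $*$-homomorphism and $R=\rho(1)\in\M(\D)$;
\item $v\in\Q(\D)$, $v^*v=\Phi(1)$ and $vv^*=\pi(R)$;
\item for every contraction $a\in\BB$ there is a contraction $y\in R\M(\D)R$ with $\|y-\rho(a)\|\le\e$ and $\pi(y)=v\Phi(a)v^*$.
\end{itemize}
\end{definition}

\begin{lemma}\label{decay}
If $(\rho,v)$ is an $\e$-lifting, $\e>0$, and $b\in\D$ is a contraction, then $\|\rho(1-Q_j)b\|\le2\sqrt\e$ for all large $j$. In particular, for a $0$-lifting, $\rho(Q_j)\to\rho(1)$ strictly.
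\end{lemma}

\begin{proof}
The functions $f_j(\varphi)=\varphi(b^*\rho(1-Q_j)b)$ decrease pointwise to $0$ on the compact quasi-state space of $\D$. Each is within $\e$ of a continuous function. Thus every point has a neighbourhood on which some $f_j$ is smaller than $3\e$. By compactness and monotonicity, $f_j\le3\e$ everywhere for large $j$.
\end{proof}

\begin{lemma}\label{baire}
Let $(\rho,v)$ and $(\rho',v')$ be $\e$-liftings, $0<\e\le1$. Suppose that $z\in\Phi(1)\Q(\D)\Phi(1)$ commutes with the range of $\Phi$, and that $T\in\rho'(1)\M(\D)\rho(1)$ is a contraction with $\pi(T)=v'zv^*$. Put $T_j=\rho'(s^j)^*T\rho(s^j)$. Then for all large $j$
$$\|T\rho(s^j)-\rho'(s^j)T_j\|\le7\sqrt\e,\qquad\sup_{\|a\|\le1}\|T_j\rho(a)-\rho'(a)T_j\|\le7\sqrt\e.$$
\end{lemma}

\begin{proof}
For a contraction $a$, the element $\partial(a)=T\rho(a)-\rho'(a)T$ is within $2\e$ of $\D$. Let $(b_m)_{m\in\N}$ be an approximate unit of $\D$. The sets
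$$C_m=\{a:\|a\|\le1,\ \|\partial(a)(1-b_m)\|\le3\e\}$$
are convex, symmetric and closed in the weak operator topology, and they cover the unit ball. By the Baire theorem some $C_m$ has interior in the ball.

Hence there is $a_0$ such that, for all large $j$, we have $a_0=Q_ja_0Q_j$ and $a_0\pm a\in C_m$ for all contractions $a\in(1-Q_j)\BB(1-Q_j)$. All such $a$ then belong to $C_m$. For large $j$, Lemma \ref{decay} applied to $b_m$ gives
$$\|\partial(a)\rho(1-Q_j)\|\le3\e+4\sqrt\e\le7\sqrt\e$$
for all these $a$. Substitute $s^ja(s^j)^*$ for $a$ and multiply by $\rho(s^j)$ on the right. For every contraction $a\in\BB$ we get
$$\|T\rho(s^j)\rho(a)-\rho'(s^j)\rho'(a)T_j\|\le7\sqrt\e.$$
Taking $a=1$ gives the first estimate. Multiplying by $\rho'(s^j)^*$ gives the second.
\end{proof}

\begin{lemma}\label{limit}
If $\Phi$ has an $\e$-lifting for every $\e>0$, then it has a $0$-lifting.
\end{lemma}

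\begin{proof}
Let $(\rho,v)$ be an $\e$-lifting and $(\rho',v')$ an $\e'$-lifting, where $0<\e'\le\e\le10^{-4}$. Put $R=\rho(1)$, $R'=\rho'(1)$, and take $T$ as in Lemma \ref{baire} for $z=\Phi(1)$. Then $R-T^*T$ and $R'-TT^*$ are contractions in $\D$. Lemma \ref{decay}, together with the first estimate of Lemma \ref{baire} for $T$ and for $T^*$, gives for large $j$
$$\|T_j^*T_j-R\|\le16\sqrt\e,\qquad\|T_jT_j^*-R'\|\le16\sqrt\e.$$

Replace $\rho(s^j)$ and $\rho'(s^j)$ in $T_j$ by their approximants from $\M(\D)$. This yields a contraction $T'\in R'\M(\D)R$ with $\|T'-T_j\|\le2\e$ and $\pi(T')=v'v^*$. Its polar part $U$ lies in $\M(\D)$ and satisfies
$$U^*U=R,\quad UU^*=R',\quad\pi(U)=v'v^*,\quad\|U-T_j\|\le22\sqrt\e.$$
So $(U^*\rho'(\cdot)U,v)$ is an $\e'$-lifting, and by Lemma \ref{baire} we have $\|U^*\rho'(\cdot)U-\rho\|\le51\sqrt\e$.

By iteration we obtain $4^{-n}10^{-4}$-liftings $(\rho_n,v)$, with the same $R$ and $v$, such that $(\rho_n)$ is a Cauchy sequence in norm. Its limit, together with $v$, is a $0$-lifting.
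\end{proof}

For $\D=\K$ the next lemma is a case of the Johnson--Parrott theorem \cite{jp}.

\begin{lemma}\label{commutant}
Let $(\rho,v)$ be a $0$-lifting, and let $\mathcal Z$ be the commutant of the range of $\rho$ in $\rho(1)\M(\D)\rho(1)$. Then $\pi$ is injective on $\mathcal Z$. Moreover, $vzv^*\in\pi[\mathcal Z]$ whenever $z\in\Phi(1)\Q(\D)\Phi(1)$ commutes with the range of $\Phi$.
\end{lemma}

\begin{proof}
If $t\in\mathcal Z\cap\D$, then $t=\rho(s^j)^*t\rho(s^j)\to0$ by Lemma \ref{decay}. This proves injectivity.

Let $\|z\|\le1$ and $\eta>0$. Lemma \ref{baire} gives a lift $X\in\rho(1)\M(\D)\rho(1)$ of $vzv^*$ with $\|[X,\rho(a)]\|\le\eta$ for all contractions $a$. Average the conjugates of $X$ in $\D^{**}$ over the image under $\rho$ of the locally finite group of finitely supported signed permutations. We get $X'\in\rho(1)\D^{**}\rho(1)$ which commutes with the range of $\rho$ and satisfies $\|X-X'\|\le\eta$.

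The map $Y\mapsto\sum_i\rho(e_{i0})Y\rho(e_{0i})$ is contractive and fixes $X'$. It sends $X$ into $\mathcal Z$, since the series converges strictly by Lemma \ref{decay}. So $X$ is within $2\eta$ of $\mathcal Z$. As $\pi[\mathcal Z]$ is closed, it contains $vzv^*$.
\end{proof}

\subsection{The Cohen model}
Let $V$ satisfy {\sf CH}, and let $G\colon\omega_2\to2$ be generic for finite partial functions. The Cohen model is $V[G]$. If $S\in V$ is a subset of $\omega_2$ of size at most $\omega_1$, then $V[G\restriction S]$ satisfies {\sf CH} and $V[G]$ is a Cohen model over it.

As $2^\omega=\omega_2$ in $V[G]$, we may fix there an almost disjoint family of $\omega_2$ infinite subsets of $\N$. Let $p_\alpha\in\BB$, for $\alpha<\omega_2$, be the corresponding diagonal projections.

\begin{lemma}\label{coherent}
In the Cohen model, let $D$ be a countably infinite set and $(Z,d)$ a separable metric space. Suppose that $F\colon D^\N\to Z^\N$ satisfies
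$$d(F(x)_k,F(y)_k)\to0\ \text{ along }\ \{k:x_k=y_k\}$$
for all $x,y$. Then there are $\psi_k\colon D\to Z$ such that $d(F(x)_k,\psi_k(x_k))\to0$ for every $x\in D^\N$.
\end{lemma}

\begin{proof}
Moving each $F(x)_k$ by less than $1/(k+1)$, we may assume that $Z$ is countable, and then that $D,Z\subseteq\N$. Call $\psi=(\psi_k)$ \emph{$r$-good for $x$} if $\limsup_kd(F(x)_k,\psi_k(x_k))\le r$.

Suppose that each $\psi$ fails to be $0$-good for some $x=H(\psi)$. By {\sf CH} and the c.c.c., closing off under supports of names gives $\alpha<\omega_2$ of cofinality $\omega_1$ such that $W=V[G\restriction\alpha]$ contains $D,Z,d$ and the restrictions of $F$ and $H$ to $W$.

Take $c\in D^\N$ which is Cohen generic over $W$. The pair $(c,F(c))$ belongs to an extension of $W$ by a countable forcing $\mathbb P=\mathrm{Fn}(\N,D)\times\mathrm{Fn}(\N,2)$ whose first factor adds $c$. Let $\dot y$ name $F(c)$. Working in $W$, define $\psi^p$ for $p\in\mathbb P$ as follows. If $p$ does not decide $c_k$ and $a\in D$, choose an extension of $p$ which forces $c_k=a$ and decides $\dot y_k$, and let $\psi^p_k(a)$ be the decided value. The remaining finitely many $\psi_k^p$ are arbitrary.

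Fix a rational $r>0$. For each $x\in D^\N\cap W$ there are $p$ and $N$ such that $p$ forces $d(\dot y_k,F(x)_k)\le r$ whenever $k\ge N$ and $c_k=x_k$. Then $\psi^p$ is $r$-good for $x$.

In fact a single $p$ works for all $x\in W$. Otherwise choose in $W$, for every $p$, a point $x^p$, a number $r_p>r$ and an infinite set $Y_p$ on which $d(F(x^p)_k,\psi^p_k(x^p_k))\ge r_p$. Shrink the countably many sets $Y_p$ to make them pairwise disjoint, and let $x\in W$ agree with $x^p$ on $Y_p$. By the hypothesis on $F$, no $\psi^p$ is $r$-good for $x$, a contradiction.

So $W$ contains a sequence $(\psi^{(n)})_{n\ge1}$ with $\psi^{(n)}$ being $1/n$-good for all $x\in W$. Consequently
$$\limsup_k\ \sup_{a\in D}d(\psi^{(n)}_k(a),\psi^{(n')}_k(a))\le1/n+1/n'.$$
In $W$ let $n(k)\to\infty$ so slowly that $\sup_ad(\psi^{(n)}_k(a),\psi^{(n(k))}_k(a))\le3/n$ for all $n\le n(k)$. Then $\psi=(\psi_k^{(n(k))})_k\in W$ is $0$-good for every $x\in W$, including $H(\psi)$. This is a contradiction.
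\end{proof}

The next lemma abstracts and extends the forcing argument of \cite[\S3]{gk}.

\begin{lemma}\label{copies}
In the Cohen model, let $X_i$ be second countable spaces, and let $e_i\colon\omega_2\to X_i$ and $h\colon\omega_2^\N\to\N^\N$ be functions. Let $O_{i,m}\subseteq X_i^2$ and $O'_i\subseteq X_i^3$ be open sets such that for all $i,m\in\N$ and $\alpha\ne\beta$
$$(e_i(\alpha),e_i(\alpha))\in O_{i,m},\qquad(e_i(\alpha),e_i(\beta),e_i(\alpha))\in O'_i.$$
Then there are $\gamma_0,\gamma_1,\gamma_2\in\omega_2^\N$, pairwise different at every coordinate, such that for infinitely many $i$
$$(x_0,x_1)\in O_{i,m},\qquad(x_0,x_2)\in O_{i,m},\qquad(x_0,x_1,x_2)\in O'_i,$$
where $x_l=e_i(\gamma_l(i))$ and $m=\max_{l<3}h(\gamma_l)(i)$.
\end{lemma}

When $O_i'$ is not specified, we take $O_i'=X_i^3$.

\begin{proof}
Coding each point by the set of its basic neighbourhoods, we may assume that $X_i=2^\N$. After adding countably many coordinates of $G$ to the ground model, the open sets are coded in $V$ and the hypotheses are forced by the empty condition.

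Each $e_i(\alpha)$ is forced to be a Borel function, coded in $V$, of $G\restriction S_{i,\alpha}$ for some countable $S_{i,\alpha}$. We may arrange that these supports contain pairwise disjoint infinite sets. By {\sf CH} and the $\Delta$-system lemma, for each $i$ there is $A_i\in[\omega_2]^{\omega_2}$ such that $(S_{i,\alpha})_{\alpha\in A_i}$ is a $\Delta$-system. Add the coordinates from all the roots to the ground model and discard countably many $\alpha$. Now the sets $S_{i,\alpha}$, $\alpha\in A_i$, are infinite and pairwise disjoint. An enumeration of $S_{i,\alpha}$ turns $G\restriction S_{i,\alpha}$ into a Cohen real $c_{i,\alpha}\in2^\N$. By {\sf CH} we may shrink $A_i$ so that $e_i(\alpha)=f_i(c_{i,\alpha})$ is forced for a single Borel function $f_i$.

In the ground model, recursively choose $\gamma_\xi\in\prod_iA_i$ for $\xi<\omega_2$ so that the sets $S_{i,\gamma_\xi(i)}$ are disjoint for distinct pairs $(\xi,i)$. Put $S_\xi=\bigcup_iS_{i,\gamma_\xi(i)}$, and let $R_\xi$ be a countable support of a name for $h(\gamma_\xi)$. Each $R_\xi$ meets only countably many $S_\eta$. By the free set theorem there are three indices, which we call $0,1,2$, with $R_l\cap S_{l'}=\varnothing$ for $l\ne l'$.

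Let $p$ be any condition, and let $i$ be any integer so large that the domain of $p$ misses the three sets $S_{i,\gamma_l(i)}$. It suffices to extend $p$ to force the conclusion for $i$. Call the finite information which a condition gives about $c_l=c_{i,\gamma_l(i)}$ its $l$-th \emph{stem}.

For $l=0,1,2$ in turn, extend the condition within $R_l$ to decide $h(\gamma_l)(i)$. Only the $l$-th stem can grow, and we then copy it to the other two. Now $m$ is decided and the three stems are equal. Since $O_{i,m}$ is open, the common stem has an extension $t$ forcing $f_i(c_0)\in U$ for a basic open $U$ with $U^2\subseteq O_{i,m}$.

It is forced that $(f_i(c_0),f_i(c_1),f_i(c_0))\in O_i'$. So there are stems $t_0,t_1\supseteq t$ and basic open sets $U_0,U_1$ with $U_0\times U_1\times U_0\subseteq O_i'$, such that $t_l$ forces $f_i(c_l)\in U_l$. The extension with stems $t_0,t_1,t_0$ is as required.
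\end{proof}

\section{Homomorphisms of $\BB$ in the Cohen model}

The following proposition holds in {\sf ZFC}. For $\D=\K$, its spectral gap argument is due to Farah \cite[\S5]{farah-index}.

\begin{proposition}\label{asymptotic}
Let $\D$ be exact and let $\Phi\colon\BB\to\Q(\D)$ be a $*$-homomorphism. There are integers $n_k$, projections $R_k\in M_{n_k}(\M(\D))$, columns $v_k\in M_{n_k,1}(\Q(\D))$ with $v_k^*v_k=\Phi(1)$ and $v_kv_k^*=\pi(R_k)$, and maps
$$\Psi_k\colon\BB^\N\to\M_k:=R_kM_{n_k}(\M(\D))R_k$$
such that
\begin{enumerate}
\item[(a)] $\|\Psi_k(x)\|\le\|x\|$;
\item[(b)] $x\mapsto(\Psi_k(x))_k$ induces a unital $*$-homomorphism into $\prod\M_k/\bigoplus\M_k$;
\item[(c)] $\pi(\Psi_k(x))=v_k\Phi(x_k)v_k^*$ for every $k$ and $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be a finite generating set of $\Gamma=\mathrm{SL}_3(\mathbb Z)$. By property (T) \cite{bhv} there is $\kappa\in(0,1)$ such that, for every unitary representation $\mu$ of $\Gamma$, the operator
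$$\Delta(\mu)=\sum_{g\in S}(1-\mu(g))^*(1-\mu(g))$$
has spectrum in $\{0\}\cup[\kappa,\infty)$. Its kernel consists of the invariant vectors.

The group $\Gamma$ acts $2$-transitively on the projective plane over each finite prime field. The functions with sum zero therefore give irreducible representations $\lambda_k$ on $\C^{n_k}$ by real orthogonal matrices, with $n_k$ strictly increasing. Identify $\ell_2$ with $\bigoplus_k\C^{n_k}\otimes\ell_2$ and put
$$\sigma(g)=\bigoplus_k\lambda_k(g)\otimes1,\qquad\widehat x=\bigoplus_k1\otimes x_k\quad(x\in\BB^\N).$$
These operators commute. Let $(\zeta_j)$ be the standard basis of $\C^{n_k}$. Define an isometry $\omega_k\in M_{n_k,1}(\BB)$ by $\omega_k\xi=n_k^{-1/2}\sum_j\zeta_j\otimes(\zeta_j\otimes\xi)$. By Schur's lemma, $\omega_k\omega_k^*$ is the kernel projection of $\Delta(\lambda_k\otimes\sigma)$. Also
\begin{equation}\label{omega}
(1\otimes\widehat x)\omega_k=\omega_kx_k.
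\end{equation}
Choose contractions $u_g\in\M(\D)$ lifting $\Phi(\sigma(g))$, and lifts $X(x)$ of $\Phi(\widehat x)$ with $\|X(x)\|\le\|x\|$. Put
$$D_k=\sum_{g\in S}(1-\lambda_k(g)\otimes u_g)^*(1-\lambda_k(g)\otimes u_g).$$

The algebra $\prod M_{n_k}(\M(\D))/\bigoplus M_{n_k}(\M(\D))$ contains commuting copies of $\M(\D)$ and $\mathcal L=\prod M_{n_k}/\bigoplus M_{n_k}$. Let $\lambda(g)\in\mathcal L$ and $D$ be the classes of $(\lambda_k(g))$ and $(D_k)$. Represent the algebra generated by $\mathcal L$ and $\M(\D)$ faithfully and unitally on a Hilbert space $H$. The subspaces $H_1=\overline{\D H}$ and $H_0=H_1^\perp$ are reducing.

On $H_0$ the action of $\M(\D)$ factors through $\Q(\D)$. On $\Phi(1)H_0$, the operator $D$ is $\Delta$ of the unitary representation $g\mapsto\lambda(g)\Phi(\sigma(g))$. On the rest of $H_0$ it is the scalar $|S|$. So $D\restriction H_0$ has spectrum in $\{0\}\cup[\kappa,\infty)$ and commutes with every $X(x)$.

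We claim that $D\restriction H_1\ge\delta$, where $\delta=(\kappa/(5|S|))^2$. By exactness,
$$\Big(\big(\textstyle\prod M_{n_k}\big)\otimes_{\min}\D\Big)\Big/\Big(\big(\textstyle\bigoplus M_{n_k}\big)\otimes_{\min}\D\Big)=\mathcal L\otimes_{\min}\D.$$
Thus $H_1$ carries a nondegenerate representation of $\mathcal L\otimes_{\min}\D$, which extends to $\mathcal L\otimes_{\min}\M(\D)$. It is therefore enough to prove $D\ge\delta$ in a tensor product of faithful representations of $\mathcal L$ and $\M(\D)$, say on $L\otimes L'$.

Suppose that a unit vector $\xi$ satisfies $\langle D\xi,\xi\rangle<\delta$. View $\xi$ as a Hilbert--Schmidt operator $T\colon\overline{L'}\to L$. Then $(\lambda(g)\otimes u_g)\xi$ corresponds to $T_g=\lambda(g)Tu_g^{t}$, and $\|T_g-T\|_2<\sqrt\delta$ for $g\in S$. Hence $\|T_gT_g^*-TT^*\|_1\le2\sqrt\delta$. The operator $\lambda(g)TT^*\lambda(g)^*-T_gT_g^*$ is positive and has trace $1-\|T_g\|_2^2\le2\sqrt\delta$. By the Powers--St\o rmer inequality, the unit vector $|T^*|$ satisfies
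$$\big\|\lambda(g)|T^*|\lambda(g)^*-|T^*|\big\|_2^2\le\|\lambda(g)TT^*\lambda(g)^*-TT^*\|_1\le4\sqrt\delta.$$
Since $4|S|\sqrt\delta<\kappa$, some nonzero Hilbert--Schmidt operator on $L$ commutes with $\lambda$. So $\lambda$ has a finite-dimensional irreducible subrepresentation $\mu$, and $\Delta(\overline\mu\otimes\lambda)$ has a kernel. But $\Delta(\overline\mu\otimes\lambda_k)\ge\kappa$ whenever $n_k>\dim\mu$, and so $\Delta(\overline\mu\otimes\lambda)\ge\kappa$. This proves the claim.

Thus $D$ has spectrum in $\{0\}\cup[\delta,\infty)$. Its kernel projection $R$ annihilates $\D$, commutes with every $X(x)$, and satisfies $RX(1)=R$. Hence $x\mapsto RX(x)R$ is a $*$-homomorphism sending $1$ to $R$.

For all $k$ beyond some $k_0$, the spectrum of $D_k$ misses $[\delta/3,2\delta/3]$. For these $k$ put
$$R_k=\chi_{[0,\delta/2]}(D_k),\qquad\Psi_k(x)=R_k(1\otimes X(x))R_k,\qquad v_k=\Phi(\omega_k),$$
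where $\Phi$ is applied entrywise. The sequence $(R_k)$ represents $R$, which gives (b), and (a) is clear. Since
$$\pi(D_k)=\Phi(\Delta(\lambda_k\otimes\sigma))+|S|(1-1\otimes\Phi(1)),$$
we have $\pi(R_k)=v_kv_k^*$. Now \eqref{omega} gives (c). Finally, discard the initial indices and renumber, filling the discarded coordinates of $x$ with copies of its first remaining coordinate.
\end{proof}

\begin{lemma}\label{nohom}
In the Cohen model, if the algebras $\CC_l$ are separable and exact, then every $*$-homomorphism $\Phi\colon\BB\to\prod\CC_l/\bigoplus\CC_l$ is zero.
\end{lemma}

\begin{proof}
We may assume that each $\CC_l$ is unital. Suppose $\Phi\ne0$ and apply Proposition \ref{asymptotic} with $\D=\bigoplus\CC_l$. Then $R_k=(R_{k,l})_l$ and $\Psi_k(x)=(\Psi_{k,l}(x))_l$ belong to $X_k=\prod_lM_{n_k}(\CC_l)$, which we equip with the product of the norm topologies. For every $k$, infinitely many $R_{k,l}$ are nonzero.

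Put $e_k(\alpha)=\Psi_k(p_\alpha)$ and, for $\gamma\in\omega_2^\N$, let $p_\gamma=(p_{\gamma(k)})_k$. By (c) there is $h(\gamma)(k)$ such that $\|\Psi_{k,l}(p_\gamma)-\Psi_{k,l}(p_{\gamma(k)})\|<1/4$ for all $l\ge h(\gamma)(k)$. Apply Lemma \ref{copies} to
$$O_{k,m}=\{(y,z):\ R_{k,l}\ne0\text{ and }\|y_l-z_l\|<1/4\text{ for some }l\ge m\}.$$
We obtain everywhere different $\gamma_0,\gamma_1$ and, for infinitely many $k$, an $l$ with
$$R_{k,l}\ne0\quad\text{and}\quad\|\Psi_{k,l}(p_{\gamma_0})-\Psi_{k,l}(p_{\gamma_1})\|<3/4.$$
By almost disjointness there is an isometry $w\in\BB^\N$ with $w^*(p_{\gamma_0}-p_{\gamma_1})w=1$. So by (b)
$$\|\Psi_k(w)^*(\Psi_k(p_{\gamma_0})-\Psi_k(p_{\gamma_1}))\Psi_k(w)-R_k\|\to0.$$
By (a) this norm exceeds $1/4$ infinitely often, a contradiction.
\end{proof}

\begin{theorem}\label{key}
In the Cohen model, if $\D$ is separable, exact and stable, then every $*$-homomorphism $\Phi\colon\BB\to\Q(\D)$ has a $0$-lifting.
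\end{theorem}

\begin{proof}
Apply Proposition \ref{asymptotic}. By stability, $\M(\D)$ contains $n_k$ isometries whose range projections sum to $1$. Using them we regard $R_k$ and $\Psi_k(x)$ as elements of $\M(\D)$, and $v_k$ as an element of $\Q(\D)$.

\smallskip
\emph{Step 1. For every infinite $Y\subseteq\N$ and all $x,y\in\BB^\N$,}
\begin{equation}\label{local}
\limsup_{k\in Y}\|\Psi_k(x)-\Psi_k(y)\|\le\limsup_{k\in Y}\|x_k-y_k\|.
\end{equation}
By (c), $\Psi_k(a\chi_{\N\setminus Y})\in\D$ for $k\in Y$ and $a\in\BB$. So $a\mapsto(\Psi_k(a\chi_{\N\setminus Y}))_{k\in Y}$ induces a $*$-homomorphism into $\prod_Y\D/\bigoplus_Y\D$. It is zero by Lemma \ref{nohom}. Thus $\Psi_k(\chi_{\N\setminus Y})\to0$ along $Y$. By (a) and (b), the left side of \eqref{local} is then at most $\|(x-y)\chi_Y\|$. Applying this to the tails of $Y$ gives \eqref{local}.

\smallskip
\emph{Step 2. There are normal $*$-homomorphisms $\rho_k\colon\BB\to R_k\D^{**}R_k$ such that}
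\begin{equation}\label{compact}
\|\Psi_k(x)-\rho_k(x_k)\|\to0\quad\text{for all }x\in\K^\N.
\end{equation}
Let $D$ be a countable dense subset of the ball of radius $2$ in $\K+\C1$. For $x\in D^\N$ put $F(x)_k=\Psi_k(x)-\Psi_k(x_k)$, where in the last term $x_k$ is regarded as a constant sequence. By (c), $F(x)_k$ lies in the separable space $\D$. By \eqref{local}, Lemma \ref{coherent} applies to $F$. Adding $\Psi_k(a)$ back, we obtain maps $\psi_k\colon D\to R_k\M(\D)R_k$ with
$$\|\Psi_k(x)-\psi_k(x_k)\|\to0\quad\text{for all }x\in D^\N.$$
Extend $\psi_k$ to the whole ball by using a point of $D$ within $1/(k+1)$ of the argument. By \eqref{local}, the displayed convergence then holds for all sequences in this ball.

It follows that $\psi_k$ is a $\delta_k$-$*$-homomorphism with $\delta_k\to0$. Indeed, otherwise sequences of witnesses to the failure would contradict (a) or (b). By Theorem \ref{ulam}, there are $*$-homomorphisms $\K+\C1\to R_k\D^{**}R_k$ whose uniform distances from $\psi_k$ on the unit ball tend to $0$. Let $\rho_k$ be the normal extensions of their restrictions to $\K$.

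\smallskip
\emph{Step 3. For every $x\in\BB^\N$,}
\begin{equation}\label{support}
\|\Psi_k(x)\rho_k(1)-\rho_k(x_k)\|\to0.
\end{equation}
By normality, choose finite rank projections $q_k$ such that the norm in \eqref{support} is at most $\|(\Psi_k(x)-\rho_k(x_k))\rho_k(q_k)\|+1/(k+1)$. Put $q=(q_k)$. By \eqref{compact} and (b), up to errors tending to $0$,
$$\Psi_k(x)\rho_k(q_k)\approx\Psi_k(x)\Psi_k(q)\approx\Psi_k(xq)\approx\rho_k(x_k)\rho_k(q_k).$$

\smallskip
\emph{Step 4. $\rho_k(1)=R_k$ for all large $k$.}
Suppose that $f_k=R_k-\rho_k(1)\ne0$ for all $k$ in an infinite set $Y$. For $k\in Y$ choose a cyclic representation of $\D$ whose normal extension $\tau_k$ satisfies $\tau_k(f_k)\ne0$. The range $H_k$ of $\tau_k(f_k)$ is separable. Define
$$\Theta_k(x)=\tau_k(f_k\Psi_k(x)f_k)\in\mathcal B(H_k).$$
By \eqref{support} for $x$ and $x^*$, we have $\|[f_k,\Psi_k(x)]\|\to0$. Hence $(\Theta_k)_{k\in Y}$ induces a unital $*$-homomorphism into $\prod_Y\mathcal B(H_k)/\bigoplus_Y\mathcal B(H_k)$. It vanishes on $\K^\N$ by \eqref{compact}. As each $p_\alpha$ is equivalent to $1$, we have $\|\Theta_k(p_\alpha)\|\to1$.

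Partition $Y$ into infinite sets $Y_i$. Let every $X_i$ be the product of the unit balls of $\mathcal B(H_k)$, $k\in Y$, with their weak operator topologies. Put $e_i(\alpha)=(\Theta_k(p_\alpha))_{k\in Y}$ and
$$O_{i,m}=\{(y,z):\ \|y_k+z_k\|>1.9\text{ for some }k\in Y_i,\ k\ge m\}.$$
For $\gamma\in\omega_2^\N$, let $q_\gamma\in\BB^\N$ be equal to $p_{\gamma(i)}$ on $Y_i$ and to $0$ outside $Y$. By \eqref{local}, choose $h(\gamma)(i)$ such that $\|\Theta_k(q_\gamma)-\Theta_k(p_{\gamma(i)})\|<0.1$ for all $k\in Y_i$ with $k\ge h(\gamma)(i)$.

Lemma \ref{copies} gives everywhere different $\gamma_0,\gamma_1$ such that
$$\|\Theta_k(q_{\gamma_0})+\Theta_k(q_{\gamma_1})\|>1.7$$
for infinitely many $k$. But $q_{\gamma_0}q_{\gamma_1}\in\K^\N$, so the images of $q_{\gamma_0}$ and $q_{\gamma_1}$ in the quotient are orthogonal projections. Their sum has norm at most $1$, a contradiction.

\smallskip
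By Steps 3 and 4, $\|\Psi_k(x)-\rho_k(x_k)\|\to0$ for every $x\in\BB^\N$. Given $\e>0$, it follows that $(\rho_k,v_k)$ is an $\e$-lifting for all large $k$. Otherwise, form a sequence $x$ of contractions such that $x_k$ witnesses the failure for infinitely many $k$. By (a) and (c), $y=\Psi_k(x)$ is a suitable approximant for $x_k$ when $k$ is large, a contradiction. Lemma \ref{limit} completes the proof.
\end{proof}

\section{Coronas of stabilizations and reduced products}

Let $M$ be $\M(\A\otimes\K)$ or a properly infinite von Neumann algebra. Fix isometries $w_n\in M$ with $\sum w_nw_n^*=1$, strictly in the first case and strongly in the second. In the first case take them in $1\otimes\BB$. Then
$$\iota\colon\BB\to M,\quad\iota(e_{mn})=w_mw_n^*,\qquad\qquad J\colon M\to M,\quad J(x)=\sum_nw_nxw_n^*$$
define unital $*$-homomorphisms with commuting ranges, where $\iota$ is extended by strict, respectively strong, continuity.

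\begin{theorem}\label{general}
In the Cohen model, if $\D$ is separable, exact and stable, then every $*$-homomorphism $\Phi\colon M\to\Q(\D)$ is liftable. The lifting $\rho$ can be chosen with $\ker\rho\subseteq\ker(\Phi\circ J)$.
\end{theorem}

\begin{proof}
By Theorem \ref{key}, $\Phi\circ\iota$ has a $0$-lifting $(\rho_0,v_0)$. By Lemma \ref{commutant} there is a unique $*$-homomorphism $\rho_1$ from $M$ into the commutant $\mathcal Z$ of $\rho_0$ such that $\pi(\rho_1(x))=v_0\Phi(J(x))v_0^*$. Put
$$\rho(x)=\rho_0(e_{00})\rho_1(x),\qquad v=v_0\Phi(w_0).$$
Then $v^*v=\Phi(1)$ and $\pi(\rho(x))=v_0\Phi(w_0xw_0^*)v_0^*=v\Phi(x)v^*$. The assertion on kernels follows from $\rho_1(x)=\sum_n\rho_0(e_{n0})\rho(x)\rho_0(e_{0n})$.
\end{proof}

\begin{corollary}\label{coronas}
In the Cohen model, let $\A$ be any C*-algebra and $\CC$ a separable exact one. Then $\Q(\A\otimes\K)$ embeds into $\Q(\CC\otimes\K)$ if and only if $\A\otimes\K$ embeds into $\CC\otimes\K$. The two coronas are isomorphic if and only if $\A\otimes\K\cong\CC\otimes\K$.
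\end{corollary}

\begin{proof}
Put $\D=\CC\otimes\K$ and $M=\M(\A\otimes\K)$. Suppose $\A\otimes\K\subseteq\D$, and consider the countably generated Hilbert $\D$-module $E=\overline{(\A\otimes\K)\D}$. An approximate unit of $\A\otimes\K$ is also one for $\K(E)$. Hence $M$ embeds into $\M(\K(E))$ and meets $\K(E)$ exactly in $\A\otimes\K$. By Kasparov's stabilization theorem, $\Q(\K(E))$ is a corner of $\Q(\D)$. This direction holds in {\sf ZFC}.

Conversely, let $\Phi\colon M\to\Q(\D)$ have kernel $\A\otimes\K$, and use the notation of the preceding proof. Then $\rho(x)\in\D$ exactly when $x\in\A\otimes\K$. If $J(x)\in\A\otimes\K$, then $x=w_n^*J(x)w_n\to0$. So $\Phi\circ J$ is injective, hence so is $\rho$, and $\A\otimes\K$ embeds into $\D$.

Suppose in addition that $\Phi$ is onto, and put $e=\rho_0(e_{00})$. For $y\in e\M(\D)e$, the element $t=\sum_n\rho_0(e_{n0})y\rho_0(e_{0n})$ belongs to $\mathcal Z$. So $v_0^*\pi(t)v_0$ is the image of an element of $\Q(\A\otimes\K)$ commuting with $\pi\circ\iota$. We now know that $\A\otimes\K$ is separable, so Lemma \ref{commutant} applies to the $0$-lifting $(\iota,1)$ of $\pi\circ\iota$. It lifts this element to the commutant of $\iota$, which is $J[M]$. Thus $t=\rho_1(x)$ and $y=\rho(x)$ for some $x\in M$. Consequently $\A\otimes\K\cong e\D e$.

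Let $I$ be the ideal of $\D$ generated by $e\D e$. Since $v^*\pi(e)v=1$, the corona of the stable algebra $\D/I$ is zero, so $I=\D$. By Brown's theorem \cite{brown}, the full corner $e\D e$ is stably isomorphic to $\D$. Both algebras are stable, so $\A\otimes\K\cong\D$. The converse is immediate.
\end{proof}

For example, by Kirchberg's embedding theorem \cite{kp}, in the Cohen model $\Q(\A\otimes\K)$ embeds into $\Q(\mathcal O_2\otimes\K)$ exactly when $\A$ is separable and exact.

\begin{corollary}\label{calkin}
In the Cohen model:
\begin{enumerate}
\item $\Q(\A\otimes\K)\in\E$ if and only if $\A$ embeds into $\K$.
\item A properly infinite von Neumann algebra is in $\E$ if and only if it embeds into $\BB$.
\item Every unital endomorphism of $\QQ$ is unitarily equivalent to a finite amplification, and every automorphism is inner.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $\CC=\C$ in Corollary \ref{coronas}. For (2), use Theorem \ref{general}, the injectivity of $J$, and the fact that $\BB\in\E$.

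For (3), let $\Phi$ be a unital endomorphism and $(\rho,v)$ a $0$-lifting of $\Phi\circ\pi$. On its support, the normal representation $\rho$ is a multiple of the identity representation. The multiplicity $d$ is finite because $\rho[\K]\subseteq\K$, and $v$ implements the required equivalence. If $\Phi$ is onto, then its range has trivial relative commutant, so $d=1$.
\end{proof}

We turn to reduced products. Here the third copy in Lemma \ref{copies} is used to produce almost invariant projections of finite rank.

\begin{theorem}\label{mf}
In the Cohen model, a separable unital C*-algebra $\A$ is MF if and only if $\A\otimes(\ell_\infty/c_0)\in\E$.
\end{theorem}

\begin{proof}
Suppose $(\varphi_k)$ represents an embedding of $\A$ into $\prod M_{d_k}/\bigoplus M_{d_k}$. Grouping consecutive coordinates, we may assume that $\|\varphi_k(a)\|\to\|a\|$ for all $a$. Then $a\otimes f\mapsto(f(k)\varphi_k(a))_k$ embeds $\A\otimes(\ell_\infty/c_0)$ into $\prod M_{d_k}/\bigoplus M_{d_k}\subseteq\QQ$.

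Conversely, let $\Phi\colon\A\otimes(\ell_\infty/c_0)\to\QQ$ be an embedding. Let $(a_j)$ be dense in $\A$, and let $T_j$ lift $\Phi(a_j\otimes1)$. Partition $\N$ into infinite sets $N_i$, and let $(N_{i,\alpha})_{\alpha<\omega_2}$ be almost disjoint infinite subsets of $N_i$. Choose
\begin{itemize}
\item pairwise orthogonal projections $P_i$ lifting $\Phi(1\otimes\chi_{N_i})$;
\item projections $E_{i,\alpha}$ lifting $\Phi(1\otimes\chi_{N_{i,\alpha}})$;
\item projections $B_\gamma$ lifting $\Phi(1\otimes\chi_{\bigcup_iN_{i,\gamma(i)}})$, for $\gamma\in\omega_2^\N$.
\end{itemize}
The operators
$$P_iB_\gamma P_i-E_{i,\gamma(i)},\qquad L_{\gamma,i}=(1-P_i)B_\gamma P_i,\qquad[T_j,E_{i,\gamma(i)}]\quad(j\le i)$$
are compact. Choose $h(\gamma)(i)\ge i$ so that each of these operators $C$ satisfies $\|C-Q_mCQ_m\|<1/(i+1)$ for all $m\ge h(\gamma)(i)$.

Let $X_i$ be the space of projections with the strong operator topology, and let $e_i(\alpha)=E_{i,\alpha}$. Let $O_{i,m}$ consist of the pairs $(E,F)$ such that
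$$\|(E-F)wQ_m\|<1/(i+1)$$
for every product $w$ of at most $i$ factors from $\{E\}\cup\{T_j,T_j^*:j\le i\}$, including $w=1$. Let $O_i'$ consist of the triples $(E,F,F')$ such that
$$\|T_jE(F'-F)\|>\|a_j\|-1/(i+1)\quad\text{for all }j\le i.$$
These sets are open. For $\alpha\ne\beta$ the operator $T_jE_{i,\alpha}(E_{i,\alpha}-E_{i,\beta})$ lifts $\Phi(a_j\otimes\chi_{N_{i,\alpha}})$, which has norm $\|a_j\|$. So Lemma \ref{copies} applies. It gives $\gamma_0,\gamma_1,\gamma_2$, an infinite set $I$ of indices, and corresponding numbers $m_i$.

In $\mathcal P=\prod_I\BB/\bigoplus_I\BB$, let $E_l$, $q$ and $t_j$ be the classes of $(E_{i,\gamma_l(i)})_i$, $(Q_{m_i})_i$ and the constant sequence $T_j$. Let $\mathcal F$ be the C*-algebra generated by $E_0,E_1,E_2$, all $t_j$, and $q\mathcal Pq$. Let $\mathcal J$ be its ideal generated by $q$, and $\mathcal J^\perp$ the annihilator of $\mathcal J$ in $\mathcal F$.

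By the definition of $O_{i,m}$, we have $(E_0-E_l)wq=0$ for every word $w$ in $E_0$ and the $t_j,t_j^*$. By induction on length, the same holds when $E_1$ and $E_2$ are allowed in $w$. Hence $E_0-E_l\in\mathcal J^\perp$, and so
$$W=E_0(E_2-E_1)\in\mathcal J^\perp.$$

Constant compact sequences lie in $q\mathcal Pq\subseteq\mathcal J$. So modulo $\mathcal J$ the map $a_j\mapsto t_j$ extends to a $*$-homomorphism on $\A$. By the choice of $h$, each $E_l$ commutes with its range. The $E_l$ also commute with each other modulo $\mathcal J$. Indeed, $E_l$ equals the class of $(P_iB_{\gamma_l}P_i)_i$ modulo $\mathcal J$, and
$$[P_iB_\gamma P_i,P_iB_{\gamma'}P_i]=P_i[B_\gamma,B_{\gamma'}]P_i-L_{\gamma,i}^*L_{\gamma',i}+L_{\gamma',i}^*L_{\gamma,i}.$$
The first term tends to $0$ because $[B_\gamma,B_{\gamma'}]$ is compact. For $\gamma,\gamma'\in\{\gamma_0,\gamma_1,\gamma_2\}$ the other two terms give elements of $q\mathcal Pq$.

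Thus modulo $\mathcal J$ the element $W$ is a difference of commuting projections and commutes with all $t_j$. The quotient map is injective on $\mathcal J^\perp$. It follows that $W=W^*=W^3$, that $Z=W^2$ is a projection commuting with all $t_j$, and that $a_j\mapsto t_jZ$ extends to a $*$-homomorphism $\A\to Z\mathcal PZ$. It is isometric, since $\|t_jZ\|\ge\|t_jW\|\ge\|a_j\|$ by the definition of $O_i'$.

Finally, by almost disjointness $W$ is represented by a sequence of compact operators. So $Z$ is represented by projections of finite ranks $d_i$, and $Z\mathcal PZ\cong\prod M_{d_i}/\bigoplus M_{d_i}$. Hence $\A$ is MF.
\end{proof}

\begin{corollary}
In the Cohen model, $\prod\A_n/\bigoplus\A_n\notin\E$ whenever some separable unital algebra $\A$ which is not MF embeds into every $\A_n$. This applies in particular if every $\A_n$ has an infinite projection.
\end{corollary}

\begin{proof}
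The reduced product contains $\A\otimes(\ell_\infty/c_0)$. For the last assertion take $\A$ to be the Toeplitz algebra, which is not MF because MF algebras are finite.
\end{proof}

\section{Concluding remarks and questions}

It was observed in \cite{gk} that $C(\omega+1,\QQ)$ embeds into $\QQ^\N$. Proposition \ref{asymptotic} shows that in every model of {\sf ZFC} the two algebras belong to $\E$ simultaneously.

\begin{proposition}
The following are equivalent:
\begin{enumerate}
\item $\E$ is closed under countable products;
\item $C(\omega+1,\QQ)\in\E$;
\item some unital endomorphism $\Phi$ of $\QQ$ induces zero on $K_1(\QQ)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (1) implies (2). Assume (2). By \cite[Corollary E]{farah-index}, every endomorphism of $\QQ$ acts on $K_1(\QQ)=\mathbb Z$ as multiplication by a nonnegative integer. The integers attached in this way to clopen subsets of $\omega+1$ are finitely additive, so some isolated point gets $0$. Passing to the corresponding corner, which is isomorphic to $\QQ$, gives (3).

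Assume (3) and apply Proposition \ref{asymptotic} to $\Phi\circ\pi$. By (b) and (c), the block diagonal operators $\operatorname{diag}(\Psi_k(x))$ define a $*$-homomorphism from $\BB^\N$ into a copy of $\QQ$, whose kernel is contained in $\K^\N$. Let $q=(q_k)$ be a sequence of finite rank projections and $w$ an isometry with $ww^*=1-q$. Each $\Psi_k(w)$ is Fredholm of index $0$ on the range of $R_k$, and these operators are asymptotically isometric. Hence they are asymptotically unitary, and the compact operators $\Psi_k(q)$ tend to $0$. Such sequences $q$ generate the ideal $\K^\N$. So the kernel is $\K^\N$ and $\QQ^\N\in\E$, which gives (1).
\end{proof}

The question from \cite{gk} whether $\QQ\cong\Q(\QQ\otimes\K)$ under {\sf CH} has a negative answer in {\sf ZFC} for a simpler reason. We have $K_0(\QQ)=0$, whereas $K_0(\Q(\QQ\otimes\K))\cong K_1(\QQ)=\mathbb Z$.

Exactness entered our proofs only through the spectral gap in Proposition \ref{asymptotic}.

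\begin{question}
Does Theorem \ref{general} hold for every separable stable $\D$?
\end{question}

For separable unital $\A$, Theorem \ref{mf} shows that in the Cohen model being MF is necessary for $\ell_\infty(\A)/c_0(\A)\in\E$. We do not know whether it is sufficient.

\begin{question}
In the Cohen model, is $\ell_\infty(\A)/c_0(\A)\in\E$ when $\A$ is the CAR algebra?
\end{question}

\end{document}
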